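\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,a4wide}

\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\R{\mathbf R}
\def\C{\mathbf C}
\def\F{\mathbf F}
\def\Ot{\mathcal O}
\def\I{\mathcal I}
\def\D{\mathcal D}
\def\HH{\mathcal H}
\def\BB{\mathcal B}
\def\Ht{\widetilde H}
\def\BM{\mathrm{BM}}
\def\ad{\mathrm{ad}}
\def\Fl{\mathrm{Fl}}
\def\Lie{\mathop{\mathrm{Lie}}\nolimits}
\def\Ext{\mathop{\mathrm{Ext}}\nolimits}
\def\Spa{\mathop{\mathrm{Spa}}\nolimits}
\def\et{\text{\'et}}
\def\Xbar{\overline X}
\def\Ybar{\overline Y}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{example}[subsection]{Example}

\begin{document}

\title{The Codimension of Completed Homology\\ for Hermitian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
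\maketitle

\section{Introduction}

Let $G$ be a connected semisimple group over $\Q$, none of whose $\Q$-simple factors is compact over $\R$, and suppose that its symmetric space $\D$ is Hermitian, of complex dimension $d\ge 1$. Fix a prime $p$ and a uniform open subgroup $K\subset G(\Q_p)$, small enough to map isomorphically onto a neat subgroup of $G^{\ad}(\Q_p)$. Put $K_n=K^{p^n}$. Let $\Gamma\subset G(\Q)\cap K$ be an arithmetic group, congruence or not, which acts holomorphically on $\D$. The manifolds
$$Y_n=\Gamma\backslash(\D\times K/K_n)$$
form a tower over $Y=\Gamma\backslash\D$, whose \emph{completed homology} and \emph{completed Borel--Moore homology} are
$$\Ht_i=\varprojlim_n H_i(Y_n,\Z_p),\qquad \Ht_i^{\BM}=\varprojlim_n H_i^{\BM}(Y_n,\Z_p).$$
These are finitely generated modules over the Noetherian domain $\Lambda=\Z_p[[K]]$. The \emph{codimension} of such a module $V$ is the least $a$ with $\Ext^a_\Lambda(V,\Lambda)\ne0$, or $\infty$ if $V=0$.

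Calegari and Emerton \cite[conj.~1.5]{CE} made a general conjecture on the size of completed homology. For our groups it predicts that $\Ht_i$ vanishes for $i>d$, that $\Ht_d$ has codimension zero and no $p$-torsion, and that for $i<d$ the codimension of $\Ht_i$ is \emph{strictly} greater than $d-i$. We prove the conjecture for every $G$ as above, in the following form.

\begin{theorem}\label{theorem:one}
Let $H_\bullet$ denote either $\Ht_\bullet$ or $\Ht^{\BM}_\bullet$. Then:
\begin{enumerate}
\item $H_i=0$ for $i>d$,
\item $H_d$ is a non-zero torsion-free $\Lambda$-module, and
\item $H_i$ has codimension at least $d-i+1$ for $i<d$.
\end{enumerate}
\end{theorem}

\begin{example}
Suppose that $Y$ is an arithmetic quotient of the complex $2$-ball. The non-strict inequality says that $\Ht_1$ is a torsion module. Part~(3) says that it is pseudo-null.
\end{example}

\begin{remark}
The new assertions are the torsion-freeness over $\Lambda$ in~(2) and the strict inequality~(3). For Shimura varieties of Hodge type, Scholze \cite{Scholze} proved that completed cohomology with compact supports vanishes above degree $d$, and deduced that $\Ht_i$ has codimension at least $d-i$. He observed that in the compact case this gives the whole conjecture apart from the strictness of the inequalities. Hansen and Johansson \cite{HJ} obtained the conjecture with non-strict inequalities for all groups of pre-abelian type. For general Shimura varieties, the vanishing is due to Rodr\'{\i}guez Camargo \cite{RC} after inverting $p$, and to He \cite{He} integrally. We include a proof of~(1) because it falls out of arguments that we need anyway.
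\end{remark}

\begin{remark}
Completed homology is usually defined adelically, at a fixed tame level. After restriction to a small open subgroup of $G(\Q_p)$ it becomes a finite direct sum of conjugates of modules of the kind considered here. Restriction affects neither codimension nor torsion-freeness, so theorem~\ref{theorem:one} applies in that setting too.
\end{remark}

Poincar\'e duality and an analysis of the Borel--Serre boundary reduce the new assertions to the following statement about the middle degree.

\begin{theorem}\label{theorem:main}
Every non-zero $\lambda\in\Lambda$ acts injectively on $\Ht_d^{\BM}$.
\end{theorem}

Dually, we have to show that $\lambda$ has dense image on completed cohomology with compact supports in degree $d$. The non-strict inequality is a consequence of the tower being perfectoid, but theorem~\ref{theorem:main} cannot follow from that property alone. Indeed, the tower of $p$-power maps over $\mathbf G_m$ is perfectoid, and its completed Borel--Moore homology in degree one is the torsion module $\Z_p$. One has to use the fact that the Hodge--Tate filtration on a Shimura variety varies as much as it can.

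We do this as follows. After extending scalars to $\C_p$, the classes coming from coherent cohomology at finite level are dense in degree $d$. Since $d$ is the top degree for coherent cohomology, these classes can all be represented with support above a single point of $Y$, and we are free to choose the point. Dividing them by $\lambda$ is then a local problem. Near the chosen point, the Hodge--Tate period map lifts to an equivariant map to $N\backslash G$, where $N$ is the unipotent radical of the Hodge--Tate parabolic. It is therefore enough to solve $\lambda F=f$, for $f$ locally constant, on the $K$-orbit of a small polydisc in $N\backslash G$. This can be done when the polydisc is in general position with respect to the leading term of $\lambda$ modulo~$p$.

The use of period coordinates to write down functions on the tower is due to Pan \cite{Pan}, and was extended to all Shimura varieties in \cite{RC}. Our study of the equation $\lambda F=f$ rests on the graded rings of Schneider and Teitelbaum \cite{ST}.

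We solve this equation in section~\ref{section:division}, and prove theorem~\ref{theorem:main} in section~\ref{section:middle}. Theorem~\ref{theorem:one} is deduced in section~\ref{section:other}, and section~\ref{section:remarks} records some limits of the method.

\section{Division by an element of $\Lambda$}\label{section:division}

Write $C=\C_p$, and fix an isomorphism $\C\cong C$. We use the same symbol for a variety over $C$ and for the associated adic space. Let $\Fl=P\backslash G_C$ be the flag variety which receives the Hodge--Tate period map. The parabolic $P$ is attached to a minuscule cocharacter, so its unipotent radical $N$ is abelian, of dimension $d$. Put $M=P/N$, so that $N\backslash G_C\to\Fl$ is an $M$-torsor. Groups act on spaces from the right, and on functions by $(kF)(y)=F(yk)$.

The aim of this section is the following result.

\begin{prop}\label{prop:division}
Let $\lambda\in\Lambda\setminus p\Lambda$ and $n\ge0$. There exist $n'\ge n$ and an affinoid open polydisc $B\subset N\backslash G_C$, stable under $K_{n'}$, with the following property. If
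$$\BB=B\times^{K_{n'}}K,$$
then every function on $\BB$ that factors through $\BB\to K_n\backslash K$ lies in $\lambda\,\Ot(\BB)$.
\end{prop}

Here $\BB$ is a finite disjoint union of copies of $B$. The group $K$ acts continuously and isometrically on $\Ot(\BB)$, so $\Lambda$ acts as well. We first solve the corresponding problem on $K$ itself.

\begin{lemma}\label{lemma:symbol}
Let $\lambda\in\Lambda\setminus p\Lambda$. There is a conjugate $N_0$ of $N$ with the following property. For every locally constant $f:K\to C$, there is a locally analytic $F:K\to C$ which satisfies $\lambda F=f$ and is killed by $\Lie N_0$, acting by infinitesimal left translation.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_h$ be an ordered basis of $K$, and put $b_i=g_i-1$. The elements $\partial_i=\log g_i$ form a basis of a lattice $\mathfrak k$ in $\mathfrak g=\Lie G(\Q_p)$. Write $\lambda=\sum c_\alpha b^\alpha$ with $c_\alpha\in\Z_p$, let $\nu$ be the least value of $|\alpha|$ for which $c_\alpha$ is a unit, and set
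$$\sigma=\sum_{|\alpha|=\nu}\overline c_\alpha T^\alpha\in\F_p[T_1,\dots,T_h].$$

Choose a linear form $\xi:\mathfrak k\to\overline\Z_p$ whose reduction $\overline\xi\in\overline\F_p^h$ satisfies $\sigma(\overline\xi)\ne0$. The Killing form identifies $\xi$ with an element of $\mathfrak g\otimes\overline\Q_p$. This element lies in a Borel subalgebra, and hence in the Lie algebra of a conjugate of $P$ defined over $\overline\Q_p$. Let $N_0$ be the unipotent radical of that conjugate. Then $\xi$ vanishes on $\Lie N_0$. For a suitable finite extension $L/\Q_p$, we may choose a basis
$$e_j=\sum_i c_{ji}\partial_i\qquad(1\le j\le d,\quad c_{ji}\in\Ot_L)$$
of $\Lie N_0$ for which the reduction $(\overline c_{ji})$ has rank $d$.

By linearity we may assume that $f$ takes values in $\Q_p$. For $r\in p^{\Q}$ less than and close to $1$, consider the norm
$$\Big\|\sum a_\alpha b^\alpha\Big\|=\sup|a_\alpha|r^{|\alpha|}$$
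on the algebra $D(K,L)$ of locally analytic distributions. Choose $r$ so close to $1$ that $r^\nu>1/p$ and that the functional $u\mapsto u(f)$ is continuous for this norm. We also avoid the values $r=p^{-1/(p^s(p-1))}$, so that the series $\partial_i=\log(1+b_i)$ has a single term of largest norm. This term is $\pm b_i^q/q$, where $q$ is a power of $p$ independent of $i$.

Enlarge $L$ so that it contains an element $\rho$ with $|\rho|=r$, and let $\varpi$ be a uniformizer and $\kappa$ the residue field. Let $A$ be the unit ball in the completion of $D(K,L)$. By \cite[thm.~4.5]{ST}, the norm is multiplicative and
$$A/\varpi A=\kappa[T_1,\dots,T_h]$$
is a commutative polynomial ring, where $T_i$ is the class of $b_i/\rho$. After multiplying each of $e_1,\dots,e_d,\lambda$ by a scalar, we obtain elements $e_1',\dots,e_d',\lambda'$ of $A$ with reductions
$$\overline e_j=\sum_i\overline c_{ji}T_i^q\quad(1\le j\le d),\qquad\text{and}\qquad\sigma.$$

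The common zero set of the $\overline e_j$ in $\overline\F_p^h$ is a linear subspace of codimension $d$. It contains the point $\eta$ whose coordinates are the $q$th roots of those of $\overline\xi$. Since $\sigma$ has coefficients in $\F_p$, we have $\sigma(\eta)^q=\sigma(\overline\xi)\ne0$. As a polynomial ring is Cohen--Macaulay, the $\overline e_j$ therefore form a regular sequence, and $\sigma$ is not a zero divisor modulo the ideal that they generate.

Put $A_j=A/(e_1'A+\dots+e_j'A)$. The $e_j'$ commute with one another, because $N_0$ is abelian, so left multiplication by $e'_{j+1}$ is defined on $A_j$. Now an endomorphism of a $\varpi$-adically complete, torsion-free $\Ot_L$-module which is injective modulo $\varpi$ is split injective: one lifts a basis of a complement to its image modulo $\varpi$. By induction on $j$, each $A_j$ is therefore complete and torsion-free, with reduction $\kappa[T]/(\overline e_1,\dots,\overline e_j)$. One more application shows that \emph{right} multiplication by $\lambda'$ on $A_d$ is split injective.

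Since $f$ is locally constant, the functional $u\mapsto u(f)$ factors through $A_d[1/p]$. Composing it with a continuous left inverse to right multiplication by $\lambda$, we obtain a continuous functional $\Phi$ on $A[1/p]$ such that
$$\Phi(e_ju)=0,\qquad\Phi(u\lambda)=u(f)$$
for all $u$ and $j$. As $\Phi(b^\alpha)=O(r^{|\alpha|})$, Amice's theorem shows that $\Phi(u)=u(F)$ for a locally analytic function $F$. Taking $u$ to be a Dirac distribution in the two identities gives the two required properties of $F$.
\end{proof}

\noindent{\bf Proof of proposition~\ref{prop:division}.}
Let $z_0\in(N\backslash G_C)(C)$ have stabilizer $N_0$. Let $f$ be the characteristic function of a coset of $K_n$, and let $F$ be given by lemma~\ref{lemma:symbol}. Since $K$ is compact, there is an analytic neighbourhood $W$ of $1$ in $G_C$ to which all the functions $g\mapsto F(gk)$, for $k\in K$, extend. We may take $W$ to be the product of a polydisc in $N_0$ with the image of a section of $g\mapsto z_0g$ over a polydisc $B$ about $z_0$. The extended functions are killed by $\Lie N_0$, so they do not depend on the first factor. Thus there are $F_k\in\Ot(B)$ with
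$$F(gk)=F_k(z_0g)\qquad(g\in W\cap K).$$
There are only finitely many $f$ to consider, so one choice of $W$ and $B$ serves for all of them. Choose $n'\ge n$ such that $K_{n'}$ lies in $W$ and stabilizes $B$.

Restriction along $k\mapsto[z_0,k]$ is a continuous $K$-equivariant, hence $\Lambda$-linear, map from $\Ot(\BB)$ to the continuous functions on $K$. It is injective, since a function on $B$ which vanishes on $z_0K_{n'}$ has zero Taylor series at $z_0$. As $k$ runs through representatives for $K_{n'}\backslash K$, the $F_k$ define an element of $\Ot(\BB)$ which restricts to $F$. The identity $\lambda F=f$ therefore holds in $\Ot(\BB)$. \qed

\section{The middle degree}\label{section:middle}

\subsection{Reductions}

Passing to the adjoint group changes neither $K$ nor the tower, so we assume that $G$ is adjoint. Then $\D$ is a component of a Shimura datum for $G$. Choose a tame level $K^p$ containing $\Gamma$. The manifold $Y$ is a finite \'etale cover of a connected component $X$ of the Shimura variety of level $K^pK$. If $X_n$ denotes the preimage of $X$ at level $K^pK_n$, then $Y_n=Y\times_XX_n$. We regard all of these as varieties over $C$.

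Fix a smooth projective toroidal compactification $\Xbar$ of $X$, and let $\Xbar_n$ and $\Ybar_n$ be its normalizations in $X_n$ and $Y_n$. We write $\Ybar=\Ybar_0$. A subscript $\infty$ denotes the inverse limit over $n$, formed in diamonds. The underlying topological space of such a limit is the limit of the underlying spaces, and in the quasi-compact case its \'etale cohomology is the direct limit of the cohomology at finite level \cite{Diamonds}.

We shall use two results on the geometry of this tower. For Shimura varieties of Hodge type, the first goes back to \cite{Scholze}, and the second (away from the boundary) to \cite{Scholze,CS}.

\begin{theorem}[He \cite{He}]\label{theorem:He}
For every compatible system of points $x_n$ of the adic spaces $X_n$, the completion of the union of the residue fields $k(x_n)$ is perfectoid.
\end{theorem}

Finite extensions of perfectoid fields are perfectoid, so the same holds for the $Y_n$.

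\begin{theorem}[{\cite[\S4.4]{BP}, \cite[\S4]{RC}}]\label{theorem:HT}
There is a $K$-equivariant map $\pi:\Xbar_\infty\to\Fl$ such that the pullback of the $M$-torsor $N\backslash G_C\to\Fl$ is $K$-equivariantly isomorphic to the pullback of an \'etale $M$-torsor $\mathcal M$ on $\Xbar$. The torsor $\mathcal M$ is the one which defines the canonical extensions of automorphic vector bundles.
\end{theorem}

(We have trivialized Tate twists by choosing roots of unity in $C$.)

\subsection{Classes of finite level}

Let $j$ denote any of the inclusions $Y_n\subset\Ybar_n$, and put
$$\Ht^i_c(\Z/p^m)=\varinjlim_nH^i_c(Y_n,\Z/p^m),\qquad
\HH^i_m=\varinjlim_nH^i_{\et}(\Ybar_n,j_!(\Ot^+/p^m)).$$
These are smooth representations of $K$. Any equivariant map between smooth $\Z/p^m[K]$-modules is $\Lambda$-linear, a fact we use without further comment. The word ``almost'' refers to the maximal ideal of $\Ot_C$. By the primitive comparison theorem for constructible sheaves on proper varieties \cite[thm.~3.13]{Survey}, and induction on $m$, the natural map
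\begin{equation}\label{eqn:primitive}
\Ht^i_c(\Z/p^m)\otimes_{\Z_p}\Ot_C\longrightarrow\HH^i_m
\end{equation}
is an almost isomorphism.

Let $\I_n$ be the ideal sheaf of the boundary of $\Ybar_n$, in the analytic topology, and let $\I_n^+=\I_n\cap\Ot^+$. A section of $\I_n^+$ is divisible by $p^m$ in a neighbourhood of the boundary. Hence there are maps $H^d(\Ybar_n,\I_n^+)\to\HH^d_m$, compatible as $n$ and $m$ vary. The next lemma is a form of the argument of \cite[\S IV.2]{Scholze}.

\begin{lemma}\label{lemma:dense}
The groups $\Ht^i_c(\Z/p^m)$ vanish for $i>d$, and the map
$$\varinjlim_nH^d(\Ybar_n,\I_n^+)\longrightarrow\HH^d_m$$
is almost surjective.
\end{lemma}

\begin{proof}
The space $S=\varprojlim|\Ybar_n|$ is spectral of Krull dimension at most $d$, and so has cohomological dimension at most $d$. Let $\mathcal R^b$ be the direct limit of the pullbacks to $S$ of the $b$th direct images of $j_!(\Ot^+/p^m)$ under $(\Ybar_n)_{\et}\to|\Ybar_n|$. The limit of the Leray spectral sequences reads
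$$H^a(S,\mathcal R^b)\Longrightarrow\HH_m^{a+b}.$$
The stalk of $\mathcal R^b$ at $y=(y_n)$ is the direct limit of the \'etale cohomology groups of the spaces $\Spa(k(y_n),k(y_n)^+)$ with coefficients in $j_!(\Ot^+/p^m)$; see \cite[\S2.4]{Huber}.

If $y$ lies over the boundary, this stalk is zero, since the boundary is stable under generization. Otherwise it is $H^b_{\et}(\Spa(k,k^+),\Ot^+/p^m)$, where $k$ is the completion of $\bigcup k(y_n)$. By theorem~\ref{theorem:He} the field $k$ is perfectoid. The stalk is therefore almost zero for $b>0$, and almost equal to $k^+/p^m=\varinjlim k(y_n)^+/p^m$ for $b=0$.

Thus $H^i(S,\mathcal R^0)\to\HH^i_m$ is an almost isomorphism, and~(\ref{eqn:primitive}) gives the first claim. Moreover, the direct limit of the pullbacks of the $\I_n^+$ almost surjects onto $\mathcal R^0$. The second claim follows because $H^d(S,-)$ is right exact.
\end{proof}

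The Pontryagin dual of $\Ht^i_c(\Z/p^m)$ is $H_i^{\BM}(Y,\Lambda/p^m)$, and $\Ht_i^{\BM}=H_i^{\BM}(Y,\Lambda)$ is the inverse limit of these groups. In particular, lemma~\ref{lemma:dense} shows that $\Ht_i^{\BM}=0$ for $i>d$, and that $\Ht_d^{\BM}$ has no $p$-torsion.

\subsection{The image of the period map}

We have little control over the position of the polydisc in proposition~\ref{prop:division}, so we need to know that every polydisc is reached by the tower.

\begin{lemma}\label{lemma:image}
Every non-empty open subset $U$ of the adic space $\Fl$ contains the image of a point of $Y_\infty(C)$.
\end{lemma}

\begin{proof}
It suffices to show that $\pi^{-1}(U)\subset\Xbar_\infty$ is non-empty. For it then contains the preimage of a non-empty open subset of some $\Xbar_n$. That subset has a $C$-point away from the boundary, which lifts to $Y_\infty(C)$.

Let $\mathcal L$ be the anticanonical bundle of $\Fl$, which is very ample and $G$-equivariant. Pick $x\in U(C)$ and a big cell containing $x$, together with a cocharacter of $G_C$ that contracts the cell to $x$. The common zeros of $d$ general sections of $\mathcal L$ form a finite subset of the cell. Translating by a suitable value of the cocharacter, we obtain $d$ sections of $\mathcal L$ all of whose common zeros lie in $U$.

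Suppose that $\pi^{-1}(U)$ is empty. Then $\Xbar_\infty$ is covered by $d$ open sets on each of which $\pi^*\mathcal L$ is trivial. Hence $c_1(\pi^*\mathcal L)^d=0$ in $H^{2d}(\Xbar_\infty,\F_\ell(d))$ for every prime $\ell\ne p$.

By theorem~\ref{theorem:HT}, $\pi^*\mathcal L$ is the pullback of the canonical extension $\omega$ of an automorphic line bundle on $X$. Mumford's proportionality theorem \cite{Mumford} shows that the intersection number $(\omega^d)$ on $\Xbar$ is a non-zero multiple of $(\mathcal L^d)$, and so is non-zero. Choose $\ell$ not dividing $p\,(\omega^d)$. The covers $\Xbar_n\to\Xbar$ have $p$-power degree, so $c_1(\omega)^d$ is non-zero modulo $\ell$ on each $\Xbar_n$, and hence on $\Xbar_\infty$. This is a contradiction.
\end{proof}

\subsection{Classes supported above a point}

If $\Delta\subset Y$ is open, we write $\Delta_n$ for its preimage in $Y_n$. We set
$$E_m(\Delta)=\varinjlim_nH^0_{\et}(\Delta_n,\Ot^+/p^m),$$
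which for quasi-compact $\Delta$ is $H^0(\Delta_\infty,\Ot^+/p^m)$.

\begin{lemma}\label{lemma:local}
Let $\lambda\in\Lambda\setminus p\Lambda$ and $n\ge0$. There exist $x\in Y(C)$ and $c\ge0$ such that the following holds for every sufficiently small affinoid polydisc $\Delta$ about $x$. The cover $\Delta_n\to\Delta$ is split, and if $f$ is the characteristic function of one of its sheets, then $p^cf\in\lambda E_m(\Delta)$ for all $m$.
\end{lemma}

\begin{proof}
Let $n'$, $B$ and $\BB$ be as in proposition~\ref{prop:division}. The smooth map $B\to\Fl$ has a section over some non-empty open set. By lemma~\ref{lemma:image} we can therefore find $y\in Y_\infty(C)$ and $z_1\in B(C)$ with the same image in $\Fl$. Let $x$ be the image of $y$ in $Y$.

On a small polydisc $\Delta$ about $x$, the pullback of $\mathcal M$ has a section through any prescribed point of its fibre at $x$. By theorem~\ref{theorem:HT}, a suitable such section gives a $K$-equivariant map
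$$z:\Delta_\infty\longrightarrow N\backslash G_C,\qquad z(y)=z_1.$$
The set $z^{-1}(B)$ is open and stable under $K_{n'}$, so it is the preimage of an open subset of $\Delta_{n'}$. Once $\Delta$ is small enough, the cover $\Delta_{n'}\to\Delta$ is split and the sheet below $y$ lies in that subset. Let $\Delta'_\infty$ be the preimage of this sheet. Then $z$ induces a $K$-equivariant map
$$\Delta_\infty=\Delta'_\infty\times^{K_{n'}}K\longrightarrow B\times^{K_{n'}}K=\BB,$$
and hence $\Lambda$-linear maps $\Ot^+(\BB)/p^m\to E_m(\Delta)$.

Each $f$ is the pullback of the characteristic function of a fibre of $\BB\to K_n\backslash K$. By proposition~\ref{prop:division}, some $p^c$ multiplies all of these finitely many functions into $\lambda\,\Ot^+(\BB)$.
\end{proof}

\noindent{\bf Proof of theorem~\ref{theorem:main}.}
Since $\Ht_d^{\BM}$ has no $p$-torsion, we may assume that $\lambda\notin p\Lambda$. Let $\mu\in\Ht_d^{\BM}$ be killed by $\lambda$. We view $\mu$ as a compatible system of functionals
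$$\mu_m:\Ht^d_c(\Z/p^m)\to\Z/p^m,\qquad\mu_m\circ\lambda=0.$$
The almost isomorphism~(\ref{eqn:primitive}) has a canonical inverse up to multiplication by $p$. Composing this with $\mu_m\otimes1$ gives compatible $\Ot_C$-linear maps
$$\varphi_m:\HH_m^d\to\Ot_C/p^m,\qquad\varphi_m\circ\lambda=0,$$
which restrict to $p\mu_m$. Fix $n$. In the limit over $m$, the $\varphi_m$ define a functional $H^d(\Ybar_n,\I_n^+)\to\Ot_C$. Inverting $p$, we obtain
$$\varphi:H^d(\Ybar_n,\I_n)\longrightarrow C.$$
We claim that $\varphi=0$.

Let $x$ and $c$ be given by lemma~\ref{lemma:local}. Choose algebraic local parameters $t_1,\dots,t_d$ at $x$, scaled so that they identify a sufficiently small neighbourhood $\Delta$ of $x$ with the polydisc $\{|t_i|\le|p|^{-1}\}$. The subset
$$Z=\{|t_1|<1,\dots,|t_d|<1\}\subset\Delta$$
is closed in $\Delta$. It lies in a polydisc of strictly smaller radius, so it is also closed in $\Ybar$. Its complement in $\Delta$ is covered by the $d$ open sets $\{|t_i|\ge1\}$. For $a\in\Z_{\ge1}^d$, the monomial $t^{-a}$ is a section of $\Ot^+$ on their intersection.

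Given a section $s$ of $\Ot^+/p^m$ over some $\Delta_k$, regard $s\,t^{-a}$ as a \v Cech $(d-1)$-cocycle on $\Delta_k\setminus Z_k$, where $Z_k$ is the preimage of $Z$. Take its image under
$$H^{d-1}(\Delta_k\setminus Z_k)\longrightarrow H^d_{Z_k}(\Delta_k)=H^d_{Z_k}(\Ybar_k)\longrightarrow H^d(\Ybar_k),$$
the coefficients being $j_!(\Ot^+/p^m)$. This defines a map
$$\delta_a:E_m(\Delta)\longrightarrow\HH^d_m.$$
It is $K$-equivariant, because the $t_i$ come from $Y$, and so it is $\Lambda$-linear.

If $f$ is the characteristic function of a sheet of $\Delta_n$, the same construction with coefficients in $\I_n^+$ gives a class $[f\,t^{-a}]\in H^d(\Ybar_n,\I_n^+)$, whose image in $\HH^d_m$ is $\delta_a(f)$. By lemma~\ref{lemma:local} we have $p^c\delta_a(f)\in\lambda\HH^d_m$. Thus $p^c\varphi([f\,t^{-a}])$ is divisible by $p^m$ for all $m$, and so
$$\varphi([f\,t^{-a}])=0.$$

It remains to see that these classes span $H^d(\Ybar_n,\I_n)$. By GAGA we may compute this group algebraically. Let $\Sigma\subset Y_n$ be the fibre over $x$, and consider the exact sequence
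$$H^d_\Sigma(\Ybar_n,\I_n)\longrightarrow H^d(\Ybar_n,\I_n)\longrightarrow H^d(\Ybar_n\setminus\Sigma,\I_n)$$
in Zariski cohomology. Since $Y$ is connected, $\Sigma$ meets every irreducible component of $\Ybar_n$. No component of $\Ybar_n\setminus\Sigma$ is therefore proper, and the last group vanishes by Lichtenbaum's theorem \cite{Kleiman}. The local cohomology at each point of $\Sigma$ has as a basis the \v Cech classes of the $t^{-a}$ for the cover by the sets $\{t_i\ne0\}$. Restricting these cocycles to the sets $\{|t_i|\ge1\}$ shows that their images are the classes $[f\,t^{-a}]$. This proves the claim.

As $n$ was arbitrary, lemma~\ref{lemma:dense} shows that the image of $\varphi_m$ is almost zero. The only almost zero element of $\Ot_C/p^m$ is $0$. Hence $p\mu_m=0$ for all $m$, so that $p\mu=0$, and finally $\mu=0$. \qed

\section{The remaining degrees}\label{section:other}

Let $\partial$ be the boundary of the Borel--Serre compactification of $Y$. To pass from $\Ht^{\BM}_\bullet$ to $\Ht_\bullet$ we use the next lemma, whose proof follows the boundary analysis of \cite{HJ}.

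\begin{lemma}\label{lemma:boundary}
We have $H_i(\partial,\Lambda)=0$ for $i\ge d$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the space of continuous functions $K\to\F_p$. By duality and d\'evissage, it is enough to show that $H^i_c(e,\mathcal C)=0$ for $i\ge d$, where $e$ is the stratum attached to a proper rational parabolic $Q$.

Let $U$ be the unipotent radical of $Q$, and put $\Gamma_Q=\Gamma\cap Q$ and $\Gamma_U=\Gamma\cap U$. The symmetric space of $Q/U$, modulo its split centre, is a product $\D_h\times\D_l$. Here $\D_h$ is a rational boundary component of $\D$, of complex dimension $d_h$ say, and is the symmetric space of a normal semisimple subgroup $G_h$ of $Q/U$ without compact $\Q$-simple factors. Realize $\D$ as a Siegel domain of the third kind over $\D_h$ \cite[ch.~III]{AMRT}. The cone which appears has dimension at most $d-d_h$, and $\D_l$ has smaller dimension than the cone. Thus
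\begin{equation}\label{eqn:dim}
d_h+\dim_\R\D_l<d.
\end{equation}
The stratum $e$ is a bundle of compact nilmanifolds, with fundamental group $\Gamma_U$, over a manifold $e'$. In turn, $e'$ is a bundle over a quotient of $\D_l$ with fibre $\Gamma_h\backslash\D_h$, where $\Gamma_h=(\Gamma_Q/\Gamma_U)\cap G_h$.

The smooth representation $\mathcal C$ is injective over every closed subgroup of $K$. The closure $\overline\Gamma_U$ is the pro-$p$ completion of the finitely generated torsion-free nilpotent group $\Gamma_U$, and the two groups have the same cohomology with coefficients in $\mathcal C$. Hence $H^b(\Gamma_U,\mathcal C)=0$ for $b>0$, and $H^i_c(e,\mathcal C)=H^i_c(e',\mathcal C^{\Gamma_U})$.

The representation $\mathcal C^{\Gamma_U}$ is injective over $\overline\Gamma_Q/\overline\Gamma_U$, and so over the closure $J$ of $\Gamma_h$ in that group. Since $J$ is pro-$p$, it is a direct sum of copies of the space of continuous functions $J\to\F_p$. The map $J\to G_h(\Q_p)$ has finite kernel, because $\overline\Gamma_U$ is open in $U(\Q_p)$. Shapiro's lemma and lemma~\ref{lemma:dense}, applied to a subgroup of finite index in $\Gamma_h$, now give
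$$H^b_c(\Gamma_h\backslash\D_h,\mathcal C^{\Gamma_U})=0\qquad(b>d_h).$$
(This is trivial if $d_h=0$.) The lemma follows from~(\ref{eqn:dim}) and the Leray spectral sequence for $e'$.
\end{proof}

\noindent{\bf Proof of theorem~\ref{theorem:one}.}
By lemma~\ref{lemma:boundary}, the map $\Ht_i\to\Ht_i^{\BM}$ is injective for $i\ge d$. Lemma~\ref{lemma:dense} and theorem~\ref{theorem:main} therefore show that both theories vanish above degree $d$ and are torsion-free in degree $d$.

Let $H_\bullet$ be one of the two theories and $H'_\bullet$ the other. Poincar\'e duality gives a spectral sequence \cite[\S1]{CE}
$$E_2^{a,b}=\Ext^a_\Lambda(H'_b,\Lambda)\Longrightarrow H_{2d-a-b}.$$
The ring $\Lambda$ is Auslander regular \cite{Venjakob}, so for any finitely generated module $V$, every subquotient of $\Ext^a_\Lambda(V,\Lambda)$ has codimension at least $a$. Let $s\ge1$. The terms contributing to $H_{d-s}$ have $a+b=d+s$ and $b\le d$. Those with $b<d$ have $a\ge s+1$, and hence codimension at least $s+1$.

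This leaves $\Ext^s_\Lambda(H'_d,\Lambda)$. A finitely generated torsion-free module over a Noetherian domain embeds in a free module of finite rank. If $V$ is the cokernel of such an embedding of $H'_d$, then
$$\Ext^s_\Lambda(H'_d,\Lambda)\cong\Ext^{s+1}_\Lambda(V,\Lambda),$$
so this term also has codimension at least $s+1$. This proves~(3).

In particular $H_i$ is torsion for $i\ne d$, and so the rank of $H_d$ is $(-1)^d\chi(Y)$. As $\D$ is Hermitian, this number is non-zero by Harder's Gauss--Bonnet formula \cite{Harder}. This completes the proof of~(2). \qed

\section{Further remarks}\label{section:remarks}

The solutions of $\lambda F=f$ constructed in section~\ref{section:division} have denominators. They do no harm in the proof of theorem~\ref{theorem:main}, because the exponent $c$ in lemma~\ref{lemma:local} does not depend on $m$. They do prevent us from reducing the argument modulo $p$, and we have not shown that $H_d(Y,\F_p[[K]])$ is torsion-free over $\F_p[[K]]$.

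We also do not claim that the bound in part~(3) of theorem~\ref{theorem:one} is sharp. For a compact Shimura curve, $\Ht_0$ has codimension $3$, whereas the bound is $2$. Lemma~\ref{lemma:symbol} uses only the fact that every element of $\mathfrak g^*$ annihilates \emph{some} conjugate of $\Lie N$. It seems plausible that better bounds, at least after inverting $p$, could be obtained by taking into account the dimension of the variety of all such conjugates.

\end{document}
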